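\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{\textbf{Relaxation of a mechanical piston to thermal equilibrium in one dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a piston of fixed mass $M>1$ between two ideal gases in a one-dimensional potential well with a flat bottom. The system is isolated and Hamiltonian, and the number of particles is of order $n$. We prove that, as $n\to\infty$, deviations of order $n^{-1/2}$ from equilibrium converge for all macroscopic times to a Gaussian Markov process. Its mean obeys an irreversible linear kinetic equation, and every solution of this equation relaxes weakly to thermal equilibrium. In particular, the two temperatures equalize, and a piston released between gases at equal pressures ends up displaced toward the hotter one. No noise is added to the dynamics, and no weak coupling limit is taken.
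\end{abstract}

\section{Introduction}

A piston of mass $M$ moves along a line between two gases. The gas particles have unit mass. They ignore one another and collide elastically with the piston. The system is isolated, and the gases start at different temperatures. The adiabatic piston problem \cite{Ca,Li} asks whether the laws of mechanics bring the gases to a common temperature, and how.

Kinetic theory and simulations say that they do. The fluctuations of the piston carry heat, and the piston moves toward the hotter gas \cite{GP,GPL}. Kinetic theory assumes that arriving particles are uncorrelated with the piston, although in a closed system they have met it many times before. The rigorous results on the closed mechanical system known to us stop before heat is exchanged. For a fixed number of particles and $M\to\infty$, Neishtadt and Sinai \cite{NS} and Wright \cite{W1,W2} proved that the piston oscillates periodically up to times of order $M^{1/2}$. Wright \cite{W1} leaves the equalization of temperatures as a question about much longer times. Chernov, Lebowitz and Sinai \cite{CLS} let $M$ grow with the number of particles and justified a reversible equation for the first two rounds of collisions.

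The piston in an infinite gas has its own history. Its displacement is asymptotically Brownian when $M=1$ \cite{Ha,Sp}, and when $M$ grows suitably with the time of observation \cite{ST2}. For fixed $M$, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST1} obtained diffusive bounds but did not identify the limit. The obstacle is that slow particles recollide after arbitrarily long times. This obstacle disappears if the piston is confined by barriers, and in that case ergodicity and central limit theorems were proved in \cite{GLR,ET}.

This paper derives the relaxation of a closed piston system from its mechanics. We fix any $M>1$ and let the number of particles tend to infinity. We obtain a limiting equation that is valid for any fixed number of rounds of collisions, and we show that its solutions tend to thermal equilibrium. In form, the closest result is the long-time derivation of the fluctuating Boltzmann equation by Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}; see \cite{DHM} for the nonlinear equation. Those works use a dilute limit, in which recollisions are rare. Here a positive fraction of the collisions are recollisions, even on the microscopic time scale.

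Our theorem has two restrictions. It concerns initial states whose macroscopic parameters differ from equilibrium by the order of the thermal fluctuations. Also, the gases are confined by a constant force instead of rigid walls, as in a horizontal tube whose ends bend upward under gravity.

The source of irreversibility in the proof is the following. At any time, a small fraction of the particles has not yet met the piston. These particles make its future position uncertain by many interparticle distances. On the other hand, particles with different velocities can arrive together only near the points where their world lines cross. Correlations created in the past can therefore act on the piston only if it is at the right place, and it almost never is.

\section{Statement of results}

\subsection{The piston in a well}

Let $\gamma$ be the standard Gaussian density, and let $U(x)=\max(|x|-1,0)$. The piston, at position $X(\tau)$, and the gas particles, at phase points $z_i(\tau)\in\R^2$, move in the potential $U$. Put
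\[
e=\tfrac12v^2+U(x),\qquad d\nu=\exp(-U(x))\,\gamma(v)\,dx\,dv .
\]
At time zero, the following three objects are independent. The position $X(0)$ is uniform on $[-n^{-1/3},n^{-1/3}]$. The velocity of the piston is centered Gaussian with variance $1/M$. The gas is a Poisson process of intensity $nf_n\,d\nu$, where
\[
2\sqrt n\,(\sqrt{f_n}-1)\to\psi\quad\text{in }L^2(\nu).
\]
The evolution is deterministic. We observe the fields
\[
Y_\tau(\varphi)=n^{-1/2}\Bigl(\sum_i\varphi(z_i(\tau))-n\int\varphi\,d\nu\Bigr),\qquad\varphi\in L^2(\nu).
\]

\subsubsection{The kinetic equation}

Let $\Psi_\tau$ be the flow of one particle in the absence of the piston. A particle leaving the origin with velocity $v$ returns after the time $\vartheta(v)=2/|v|+2|v|\ge4$. For $\delta\le1$, the phase points that reach the origin within time $\delta$ are $\Psi_{-s}(0,v)$, $0<s<\delta$. In these coordinates $d\nu=|v|\gamma(v)\,dv\,ds$.

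Let $S$ be a linear contraction of $\cB=L^2(|v|\gamma(v)\,dv)$. We define $\cT_\delta\varphi$ by taking $\varphi\circ\Psi_\delta$ and applying $S$ to it, in the variable $v$, on this set of phase points. Since $\cT_\delta\cT_{\delta'}=\cT_{\delta+\delta'}$ when $\delta+\delta'\le1$, these operators extend to a contraction semigroup $(\cT_\tau)_{\tau\ge0}$ on $L^2(\nu)$. Its adjoint describes transport in the potential $U$ with a linear scattering law at the origin.

\subsubsection{Main result in the closed setting}

\begin{thm}\label{main}
For every $M>1$ there is a linear contraction $S$ of $\cB$ with the following properties.
\begin{itemize}
\item[(a)] As $n\to\infty$, the finite-dimensional distributions of $(Y_\tau(\varphi))_{\tau\ge0,\,\varphi\in L^2(\nu)}$ converge to those of the Gaussian Markov process with
\[
\E Y_\tau(\varphi)=\langle\psi,\cT_\tau\varphi\rangle,\qquad
\operatorname{Cov}\bigl(Y_\tau(\varphi),Y_{\tau+\tau'}(\varphi')\bigr)=\langle\varphi,\cT_{\tau'}\varphi'\rangle .
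\]
\item[(b)] As $\tau\to\infty$, $\cT_\tau$ converges weakly to the orthogonal projection $\Pi$ onto the span of $1$ and $e$.
\end{itemize}
\end{thm}

\subsubsection{Application to the adiabatic piston problem}

Take $f_n=\exp(\psi/\sqrt n)$ with $\psi=\rho_\pm+\theta_\pm(e-1)$ on $\pm x>0$. The two gases then start in Gibbs states with temperatures $1+\theta_\pm/\sqrt n+O(1/n)$. Dividing them at $X(0)$ instead of $0$ changes the initial law by $o(1)$ in total variation. Let $\widehat T_\pm(\tau)$ be the average of $v^2$ over the particles on one side of the piston. Each half-line has $\nu$-measure $2$, and the number of particles on each side is conserved. Hence, up to errors that vanish in probability,
\[
\sqrt n\,(\widehat T_\pm(\tau)-1)=\tfrac12Y_\tau\bigl((v^2-1)1_{\pm x>0}\bigr),\qquad
\sqrt n\,(X(\tau)-X(0))=Y_0(1_{x<0})-Y_\tau(1_{x<0}).
\]
The limiting mean of the first quantity is $\theta_\pm$ at $\tau=0$, and it tends to $(\theta_++\theta_-)/2$ on both sides as $\tau\to\infty$. The limiting mean of the second tends to $\rho_--\rho_+$. If the initial pressures at the piston agree, this equals $(\theta_+-\theta_-)/2$, so the piston ends up displaced toward the hotter gas. The variances do not depend on $\psi$. Thus for large $|\theta_+-\theta_-|$ these effects are visible along most individual trajectories.

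\subsection{The piston in an infinite gas}

After space and time are magnified by $n$, the piston sees an infinite gas of density one. We identify a particle with its \emph{line} $y=(x,v)$, that is, with $s\mapsto x+vs$, and we write $dy=\gamma(v)\,dx\,dv$. A state $\omega=(V,\xi)$ consists of the velocity of a piston at the origin and a set $\xi$ of occupied lines. Under the measure $\mu$, the velocity $V$ is centered Gaussian with variance $1/M$, and $\xi$ is an independent Poisson process of intensity $dy$. A collision changes the line $P$ of the piston and the line $y$ of the particle into
\begin{equation}\label{coll}
P^+=aP+(1-a)y,\qquad y^+=(1+a)P-ay,\qquad a=\frac{M-1}{M+1}\in(0,1).
\end{equation}
We use the known facts \cite{SS,ST1} that the motion is almost surely defined for all times, with locally finitely many collisions, all binary, and that the flow $\Phi_t$ seen from the piston preserves $\mu$. The position of the piston is $Q_t$, $t\in\R$, and we call it the \emph{path}.

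For $w\ge0$, let $\cS^w_t$ be generated by the lines of $\Phi_t\omega$ with $|v|\le w$. Adjoining the velocities of the piston before time $t$ gives the filtration $\cP^w_t$. Adjoining instead its velocities after time $t$ gives the decreasing family $\cF_t^w$.

Let $\varrho(\omega,v)=\gamma(v)|v-V|$ if the line $(0,v)$ does not meet the path at negative times, and $\varrho(\omega,v)=0$ otherwise. Put $dm=\varrho\,d\mu\,dv$. A \emph{$w$-kernel} is a function $g\in L^2(m)$ that is $\cP_0^w$-measurable in $\omega$ and vanishes for $|v|\le w$. A \emph{kernel} is a $0$-kernel. Define
\[
N^g_t=\sum g(\Phi_{s-}\omega,v)-\int_0^t\!\!\int(g\varrho)(\Phi_s\omega,v)\,dv\,ds .
\]
The sum is over the collisions at times $s\in(0,t]$ with particles that have never met the piston before, and $v$ is the incoming velocity. The marginal of $m$ in $v$ is $|v|\gamma(v)\,dv$, so $\cB$ is a space of kernels. We denote the orthogonal projection onto it by $g\mapsto\bar g$. For $\varphi\in\cB$, the incoming flux is $\In_t(\varphi)=N_t^\varphi$. The outgoing flux $\Out_t(\varphi)$ is defined in the same way from last collisions and outgoing velocities.

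\subsubsection{Main result in the infinite setting}

Unmarked norms are $L^2$ norms.

\begin{thm}\label{line}
Let $M>1$.
\begin{itemize}
\item[(a)] If $A=Q$, or $A=\Out(\varphi)$ with $\varphi\in\cB$, there is a kernel $h_A$ such that $\|A_t-N^{h_A}_t\|=o(\sqrt t)$. The formula $S\varphi=\bar h_{\Out(\varphi)}$ defines a linear contraction of $\cB$. Moreover, $\langle S\varphi,v\rangle=\langle\varphi,v\rangle$ and $\langle h_Q,v\rangle=1$.
\item[(b)] If $\|S\varphi\|=\|\varphi\|$, then $\varphi$ is a polynomial of degree at most two and $S\varphi=\varphi$.
\item[(c)] Let $0<K<\infty$ and $0=s_0<\dots<s_k\le1$, and let $g_1,\dots,g_k$ be kernels with $\bar g_i=0$ on $|v|\le K$. As $t\to\infty$, the conditional law of
\[
t^{-1/2}\sum_i\bigl(N^{g_i}_{s_it}-N^{g_i}_{s_{i-1}t}\bigr)
\]
given $\cP_0^K$ converges in probability to the centered Gaussian law with variance $\sum_i(s_i-s_{i-1})\|g_i\|^2$.
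\end{itemize}
\end{thm}

Part (a) produces the scattering law, and part (b) is a strict $H$-theorem for it. Part (c) replaces the hypothesis of molecular chaos. It says that the noise made by the piston remains unpredictable even if all particles with speed at most $K$ are known in advance.

\section{Preparatory material}

Constants $C$ may depend on $M$ and on fixed test functions. An estimate containing $p$ holds for every finite $p\ge1$. ``With high probability'' means with probability tending to one.

\subsection{The Poisson framework}

A line is \emph{incoming} if $xv<0$ and \emph{outgoing} if $xv>0$. The path \emph{meets} a set of lines if it meets one of them, occupied or not. Adding or removing particles on lines that a stretch of the path starting at time zero does not meet leaves that stretch unchanged. By \eqref{coll}, the stretch determines which of the lines that it meets are occupied. Thus the met lines form a stopping set. By the strong Markov property of Poisson processes \cite{Ro,LP}, the remaining lines are conditionally Poisson. The same holds if further lines are revealed in an adapted way.

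It follows that, for a $w$-kernel $g$, the process $N^g$ is a $\cP^w$-martingale with stationary increments and $\|N^g_t\|^2=t\|g\|^2$. Conversely, every square integrable $\cP^w$-martingale with stationary increments has this form. Indeed, the filtration is generated by $\cP_0^w$ and a marked point process, so the martingale is the integral of a unique predictable integrand \cite{Ja}. Uniqueness makes the integrand stationary.

For a set $A$ of lines, $\E_A$ denotes averaging over $\xi\cap A$. These operators are commuting orthogonal projections. Suppose that $|H|\le1$ and that $H$ is unaffected by changes of $\xi\cap A$ whenever the past path misses $A$. Then
\begin{equation}\label{resample}
\|H-\E_AH\|_1\le2\mu(\text{the past path meets }A).
\end{equation}
The same holds for the future path. We also use the Mecke formula and the chaos expansion for Poisson processes \cite{LP}. By the Mecke formula, the law of a random state remains absolutely continuous with respect to $\mu$ if we delete finitely many particles, or add finitely many whose lines have a conditional density.

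The system is symmetric under time reversal and under $x\mapsto-x$. The \emph{boost} $B_\eps$ adds $\eps$ to all velocities. It commutes with $\Phi_t$ and changes $Q_t$ to $Q_t+\eps t$. The image $\mu^\eps$ of $\mu$ is therefore invariant.

\subsection{Diffusive bounds and boosts}

The first lemma is a version of the counting arguments of \cite{SS,ST1}.

\begin{lem}\label{tail}
For all $t>0$, $\|\max_{|s|\le t}|Q_s|\|_p\le C_p\sqrt t$.
\end{lem}

\begin{proof}
By Kolmogorov's chaining argument, it suffices to bound $\|Q_t\|_p$. For $t\le1$, use Jensen's inequality and the stationarity of the velocity. Let $t,\lambda\ge1$ and $R=\lambda t$. By Jensen's inequality again, $|Q|<R$ on $[0,t]$ except with probability $C_p\lambda^{-p}$. Assume this, and put $b=R-Q_t\in(0,2R)$.

The number of particles between the piston and $R$ changes by the number entering through $R$ minus the number leaving. The initial number and the number entering are Poisson variables for $\omega$, with means $R$ and $t/\sqrt{2\pi}$. The final number and the number leaving count the lines of $\Phi_t\omega$ in $\{0<x<b\}$ and in $\{b<x<b+vt\}$. These sets have measures $b$ and $t/\sqrt{2\pi}$. Thus $|Q_t|$ is at most the sum of the four deviations from these measures. As a function of $b\in(0,2R)$, each of the last two deviations is a sum of at most two compensated Poisson processes and one centered Poisson variable. By Doob's inequality, all four are bounded by a variable with $L^p$ norm $C_p\sqrt{\lambda t}$. Hence $\mu(|Q_t|>\lambda\sqrt t)\le C_p\lambda^{-p/2}$.
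\end{proof}

Let $I(L,D)$ and $O(L,D)$ be the sets of incoming and of outgoing lines with $|v|>1/L$ and $|x|>D$. Summing over time intervals of length $DL$ gives
\begin{equation}\label{cone}
\mu\bigl(|Q_s|\ge D+|s|/L\text{ for some }s\bigr)\le C_p(L/D)^p,\qquad D\ge L .
\end{equation}
This bounds the probability that the past path meets $I(L,D)$ or that the future path meets $O(L,D)$. Next, let $\delta\le1$. Counting the lines that meet a rectangle of half-width $\delta^{1/4}/w$ gives
\begin{equation}\label{slow}
\mu\bigl(\text{a line of $\xi$ with $|v|\le w$ meets the path during }[0,6\delta/w^2]\bigr)\le C\delta^{1/4}.
\end{equation}

Since $Q_s=o(|s|)$, each line with $v\ne0$ meets the path for a first time $t_y\in\R$. In particular, the whole path determines $\omega$. Write $g[y]=g(\Phi_{t_y}\omega,v)$. The change of variables $x=Q_s-vs$ yields
\begin{equation}\label{palm}
\E\int_{0<t_y<t}g[y]\,dy=t\int g\,dm .
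\end{equation}
Lines with velocity $v$ are met at the asymptotic rate $|v|$, so this also gives the marginal of $m$.

For $t\ge1$ and $D\ge\sqrt t$, let $J$ be the set of lines meeting $[0,t]\times[-D,D]$. Let $J_0$ consist of the incoming lines with $D<|x|<|v|t-D$, which cross this rectangle completely. Let $J_0^-$ be its image under $v\mapsto-v$. For each $v$, the section of $J\setminus J_0$ has length at most $4D$.

\begin{lem}\label{flux}
For $\varphi\in\cB$, the flux $\In_t(\varphi)$ differs by $o(\sqrt t)$ in $L^2$ from the centered sum of $\varphi(v)$ over the lines of $\xi$ that cross $x=0$ during $(0,t)$. For $\varphi\in C_c(\R\setminus\{0\})$, this remains true if ``first collision'' means first in $[0,t]$. The time reversed statements hold for $\Out$.
\end{lem}

\begin{proof}
Both quantities have norm $\sqrt t\|\varphi\|$, so we may assume that $\varphi\in C_c(\R\setminus\{0\})$. Take $D=t^{3/5}$. Except with probability $C_pt^{-p}$, the lines of $J_0$ are first met during $(0,t)$, and no line outside $J$ is met then. On this event the contributions of $J_0$ agree. The contributions of $J\setminus J_0$ have variance $O(D)$. The exceptional event is handled with fourth moments.
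\end{proof}

\begin{lem}\label{boost}
Let $|\eps|\le1$. Let $\Lambda$ and $\Lambda^-$ be the densities of $\mu^\eps$ with respect to $\mu$ on $\xi\cap J_0$ and on $\xi\cap J_0^-$. Their $L^4$ norms are at most $\exp(C\eps^2t)$. Furthermore,
\[
C|\eps|\sqrt D+C_p\exp(C\eps^2t)(\sqrt t/D)^p
\]
bounds both $\|\Lambda-\Lambda^-\circ\Phi_t\|_1$ and the total variation distance between the laws of the path on $[0,t]$ under $\Lambda\mu$ and $\mu^\eps$.
\end{lem}

\begin{proof}
The moment bounds follow from the formula for Poisson likelihood ratios. The same formula shows that the laws of $(V,\xi\cap J)$ under $\Lambda\mu$ and $\mu^\eps$ differ by at most $C|\eps|\sqrt D$. The event $\Gamma=\{\max_{[0,t]}|Q|<D/2\}$ is determined by $(V,\xi\cap J)$, and on $\Gamma$ so is the path on $[0,t]$. On $\Gamma$ the path meets all of $J_0$, so $\Lambda1_\Gamma$ is a function of the path. It is therefore the density of a measure on paths that is within $C|\eps|\sqrt D$ of $\mu^\eps$ restricted to $\Gamma$. Since $\Phi_t$ preserves $\mu$ and $\mu^\eps$, the reversed argument shows the same for $(\Lambda^-\circ\Phi_t)1_\Gamma$. Off $\Gamma$, use the Cauchy--Schwarz inequality and Lemma \ref{tail}.
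\end{proof}

\subsection{Sweeps}\label{sweeps}

Two fast particles can carry the piston to any place. Let $P$ be the line of the piston in the state $\omega$, and let $P''=(q,V'')$ be a target line. Let $\omega''$ be obtained by deleting the $j$ particles between $0$ and $q$ and putting the piston on $P''$. We take $q>0$, the other case being symmetric.

Given $t_0\in(0,1]$ and $W$, choose a line $P'$ whose velocity is uniform on $[W,2W]$ and which crosses $P$ at a time uniform on $[t_0/3,t_0/2]$. Add the particle $y_1=(P'-aP)/(1-a)$. By \eqref{coll}, it throws the piston onto $P'$ and rebounds to the left. The piston then hits the $j$ particles in turn. Each collision multiplies its velocity by about $a$ and ejects the particle at about $1+a$ times the former velocity. If $P^*$ is the resulting line, add the particle $y_2=(P''-aP^*)/(1-a)$. It comes from the right, puts the piston on $P''$, and rebounds to the right. We call $\omega'=\omega+y_1+y_2$ a \emph{sweep} of $\omega$.

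For almost every $(\omega,P'')$, if $t_0$ is small enough and then $W$ is large enough, the following hold for every $P'$:
\begin{itemize}
\item $y_1$ and $y_2$ miss the past path of $\omega$;
\item the collisions of $\omega'$ during $[0,t_0]$ are exactly those described, and $\omega''$ has none;
\item the $j+2$ outgoing lines miss the path of $\omega''$ after time $t_0$.
\end{itemize}
This is because the speeds of the added and outgoing lines tend to infinity with $W$, while the two paths grow sublinearly. When these properties hold, we say that the sweep \emph{succeeds}. Then $\omega'$ has the past path of $\omega$ and, after time $t_0$, the path of $\omega''$. For fixed $\omega$ and $j$, the map $(P',P'')\mapsto(y_1,y_2)$ is affine with Jacobian $(1-a)^{-4}$. So if $P''$ has a density, the laws of $\omega'$ and $\omega''$ are absolutely continuous.

\subsection{Functions of both the past and the future}

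In this subsection, functions may also depend on the position $z$ of the piston on a circle of arbitrary length. It is uniform and independent of $\omega$, it evolves by $z_t=z+Q_t$, and $z_t$ is adjoined to all $\sigma$-fields with index $t$. The estimates are uniform in the length of the circle. The next two statements are in the spirit of Hopf's argument \cite{Ho}.

\begin{lem}\label{local}
For all $\eps,w_0\in(0,1)$ there is $\eta>0$ with the following property. If $w\le w_0$, $|H|\le1$, and $H$ is within $\eta$ in $L^2$ of a $\cP_0^w$-measurable function and of an $\cF_1^w$-measurable function, then $\|H-\E[H\mid\cS_0^{w_0}]\|\le\eps$. In particular, every $\Phi_s$, $s>0$, is ergodic.
\end{lem}

\begin{proof}
Call the two functions $G$ and $F$; we may assume that they are bounded by one. By \eqref{resample} and \eqref{cone}, if $D$ is large then averaging over $I(1/w_0,D)$ changes $G$ little, and averaging over $O(1/w_0,D)$ changes $F$ little. So it suffices to show that $H$ is close to a function that does not depend on $V$ or on the particles in $[-D,D]$.

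Perform a sweep with $P''$ uniform on $(D,D+1)\times(0,1)$. Then sweep $\omega''$ to an independent target uniform on $(-D-1,-D)\times(0,1)$, in the original coordinates. Choose the parameters so that both sweeps succeed, with all added and outgoing speeds above one, outside an event of small probability. For a successful sweep, $G(\omega)=G(\omega')$ and $F(\omega')=F(\omega'')$. The five states involved have fixed absolutely continuous laws. So for small $\eta$, the functions $G$, $H$ and $F$ are close in probability at each of them. Thus $H(\omega)$ is close to the value of $H$ at the final state. That state depends only on $z$, the particles outside $[-D,D]$, and the targets.

A bounded $\Phi_s$-invariant function of $\omega$ can be approximated by functions of a bounded stretch of the path, and this stretch can be shifted into the past or the future. It is therefore $\cS^{w_0}_0$-measurable for every $w_0$. By Kolmogorov's zero--one law, it is constant.
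\end{proof}

We need a version in which $w_0$ shrinks to the diffusive scale. Its proof is postponed to Section \ref{app}.

\begin{prop}\label{hopf}
For every $\eps>0$ there is $\delta_0>0$ such that the following holds for $\delta\le\delta_0$ and all sufficiently large $T$, with $w=\sqrt{\delta/T}$. If $|H|\le1$ and $H$ is within $\delta^{1/3}$ in $L^2$ of a $\cP^w_{-T}$-measurable function and of an $\cF^w_T$-measurable function, then
\[
\frac1T\int_{-T/2}^{T/2}\|H-\E[H\mid\cS_s^w]\|^2\,ds\le\eps .
\]
\end{prop}

Finally, we record Gordin's martingale approximation \cite{Go}. Call $G\in L^2(\mu)$ \emph{$w$-admissible} if
\[
\E[G\mid\cP^w_0]=0\quad\text{and}\quad\|G\|_{*,w}:=\sum_{k\ge0}\|G-\E[G\mid\cP_k^w]\|<\infty .
\]
In that case $\sum_{0\le k<t}G\circ\Phi_k$ differs by $O(1)$ in $L^2$ from a discrete time $\cP^w$-martingale with stationary increments. In particular, its norm is $O(\sqrt t)$.

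\section{Proof of the martingale approximation}\label{mart}

We prove Theorem \ref{line}(a). For $\varphi\in C_c^\infty(\R\setminus\{0\})$, let $A_t^\varphi$ be the sum of $\varphi(v^+)-\varphi(v)$ over all collisions in $(0,t]$. Throughout this section, $A$ is $Q$ or $A^\varphi$.

The sum $A^\varphi_t$ telescopes along each particle. It equals the sum of $\varphi$ over the final lines that meet the path during $[0,t]$, minus the sum over the initial lines that do so. The first sum has a compensator in backward time and the second has one in forward time. The two compensators are equal, since each is the integral of $\varphi$ over the met lines. Hence
\begin{equation}\label{Abound}
\|A_t\|\le C\sqrt t\quad(t>0),\qquad\|A_t\|_4\le C\sqrt t\quad(t\ge1),
\end{equation}
and $A_t^\varphi=\Out_t(\varphi)-\In_t(\varphi)+o(\sqrt t)$ in $L^2$ by Lemma \ref{flux}. Applying the $L^2$ bound to $\varphi(\cdot+\eps)-\varphi$ gives
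\begin{equation}\label{Aboost}
\|A_t\circ B_\eps-A_t-c_A\eps t\|\le C|\eps|\sqrt t
\end{equation}
for small $\eps$, where $c_Q=1$ and $c_{A^\varphi}=0$.

We will find a kernel $h$ with $\|A_t-N^h_t\|=o(\sqrt t)$ and $\langle h,v\rangle=c_A$. This implies Theorem \ref{line}(a). Indeed, $\|\Out_t(\varphi)\|=\sqrt t\|\varphi\|$, so the map $\varphi\mapsto h_{\Out(\varphi)}=h+\varphi$ is a linear isometry and extends to $\cB$.

We use resolvents, as in \cite{KV}, and a weak limit of correctors, as in homogenization \cite{Ko}. The main work is to show that the limiting corrector is negligible.

\paragraph*{Step 1: A candidate for the kernel.}
Let
\[
F_\lambda=\lambda\int_0^\infty e^{-\lambda s}A_s\,ds,\qquad u^w_\lambda=\E[F_\lambda\mid\cP_0^w].
\]
Then $\|F_\lambda\|^2\le C/\lambda$. Additivity of $A$ shows that the following process is a $\cP^w$-martingale, which defines a $w$-kernel $h_\lambda^w$:
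\begin{equation}\label{res}
A_t+u^w_\lambda\circ\Phi_t-u^w_\lambda-\lambda\int_0^tu^w_\lambda\circ\Phi_s\,ds=N_t^{h_\lambda^w}.
\end{equation}
Moreover, $\E[F_\lambda\mid\cP^w_t]=u_\lambda^w+\int_0^te^{-\lambda s}\,dN_s^{h_\lambda^w}$. Hence $\|h_\lambda^w\|^2\le2\lambda\|F_\lambda\|^2\le C$. From now on $\lambda\to0$ along a sequence for which $h^0_\lambda$ has a weak limit $h$.

We claim that $\langle h,v\rangle=c_A$. We have
\[
\langle h_\lambda^0,v\rangle=\lambda^2\int_0^\infty e^{-\lambda t}\,\E[A_t\In_t(v)]\,dt,
\]
so it suffices to show that $\E[A_t\In_t(v)]/t\to c_A$. Use Lemma \ref{boost} with $D=t^{3/5}$ and $\eps=b/\sqrt t$, $0<b\le1$. Together with \eqref{Abound} and \eqref{Aboost}, it gives $\E[(\Lambda-1)A_t]=c_Ab\sqrt t+o(\sqrt t)$. The chaos expansion of $\Lambda$ and Lemma \ref{flux} give $\|\Lambda-1-\eps\In_t(v)\|\le Cb^2+o(1)$. Let $t\to\infty$ and then $b\to0$.

\paragraph*{Step 2: Revealing the slow particles.}
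Let $w>0$. A \emph{test kernel} is a $w$-kernel of the form $g=g_0\chi$, where $g_0$ is a bounded kernel and $\chi$ is a bounded function of the lines in a compact subset of $\{0<|v|\le w\}$. Test kernels span a dense subspace of the $w$-kernels. Except with probability $C_pk^{-p}$, all the slow lines on which $N^g_1$ depends have been met by time $k$. So $N_1^g$ is $0$-admissible. Computing $\E[F_\lambda N_1^g]$ in the filtrations $\cP^w$ and $\cP^0$, and using dominated convergence, we find that $h_\lambda^w$ has a weak limit $h^w$ with
\begin{equation}\label{hw}
\langle h^w,g\rangle=\sum_{k\ge0}\E\bigl[N_1^g(N^h_{k+1}-N^h_k)\bigr]=\lim_{t\to\infty}t^{-1}\E[N_t^gN_t^h].
\end{equation}
Split $h$ into its parts on $|v|>w$ and on $|v|\le w$. The first part is a $w$-kernel, so \eqref{hw} implies
\[
\|h^w-h1_{|v|>w}\|\le\|h1_{|v|\le w}\|.
\]

By Mazur's lemma, we can choose a convex combination $F$ of the $F_\lambda$, with arbitrarily small $\lambda$, such that the same combination of the $h_\lambda^w$ is within $w$ of $h^w$. Put $u_w=\E[F\mid\cP_0^w]$ and $R_t=N^h_t-A_t$. By \eqref{res}, we can arrange that
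\begin{equation}\label{cob}
\|u_w\circ\Phi_t-u_w-R_t\|\le\eta(w)\sqrt t+w^2t,\qquad\text{where }\eta(w)\to0\text{ as }w\to0 .
\end{equation}
The martingale $Z_t=\E[F\mid\cP_t^w]-u_w$ satisfies $\|Z_t\|\le C\sqrt t$.

\paragraph*{Step 3: The corrector depends only on the slow particles.}
Call a kernel $g$ \emph{simple} if it is a bounded Lipschitz function of $v$ and of finitely many velocities of the piston in some interval $[-s_0,0)$, with compact support in $v\ne0$. Simple kernels are dense. For a simple $g$, define $\widetilde N^g_t$ like $N_t^g$, but start at time $s_0$ and let ``never before'' refer only to positive times. Then $\widetilde N_t^g$ is a function of the path on $[0,t]$. Since $Q_s=o(|s|)$, the difference $N^g_t-\widetilde N^g_t$ is eventually constant. Consequently $R_t$ differs by $o(\sqrt t)$, in probability, from a function of the path on $[0,t]$.

Let $\omega$ and $\omega'$ have law $\mu$ and be conditionally independent copies given $\cF_0^w$. We claim that
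\begin{equation}\label{future}
w\,|u_w(\omega)-u_w(\omega')|\to0\quad\text{in probability as }w\to0.
\end{equation}
Fix a large $j$, and let $t=j/w^2$. By \eqref{cob} and the last paragraph, we may replace the two states by $\omega_1=\Phi_t\omega$ and $\omega_2=\Phi_t\omega'$. These have the same slow lines and the same path after time $-t$.

Except with probability $C/j$, both satisfy $|Q_{-s}|<w\max(s,t)/4$ for all $s\ge0$. Work on this event. A line with $|v|>w$ that either path meets before time $-t$ then lies in $O=O(1/w,3wt/4)$. Every outgoing line is met in the past. So the two states have the same set of unmet lines with $|v|>w$, and their remaining particles differ only within $O$.

Fill the unmet set with one common Poisson process, and let $\E'$ average over it. Let $\sigma$ be the first positive time at which the path meets $O$; it is the same for both states. On $\{\sigma=\infty\}$ the two values of $F$ agree. Optional stopping gives, for each state,
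\[
\E'[F1_{\sigma=\infty}]=u_w\,\E'1_{\sigma=\infty}-\E'[Z_\sigma1_{\sigma<\infty}].
\]
By Lemma \ref{tail}, $\mu(k\le w^2\sigma<k+1)\le C_p(j+k)^{-p}$. Therefore $\mu(\sigma<\infty)\le C/j$. By Doob's inequality,
\[
\E\bigl[|Z_\sigma|1_{\sigma<\infty}\bigr]\le\sum_{k\ge0}\frac{C\sqrt{k+1}}{w}(j+k)^{-3}\le\frac C{jw}.
\]
Subtracting the two identities and letting $j\to\infty$ proves \eqref{future}.

Fix $\theta\in\R$ and let $H_w=\exp(i\theta wu_w)$. It is $\cP^w_0$-measurable, and by \eqref{future} it is within $o(1)$ of an $\cF_0^w$-measurable function. By \eqref{cob}, $\|H_w\circ\Phi_s-H_w\|\le C\sqrt\delta$ for $|s|\le T=\delta/w^2$. So Proposition \ref{hopf} applies when $\delta$ is small. Its conclusion transfers to $s=0$ at a cost $C\sqrt\delta$. Letting $\delta\to0$, we obtain
\begin{equation}\label{slowonly}
\|H_w-\E[H_w\mid\cS_0^w]\|\to0\quad\text{as }w\to0.
\end{equation}

\paragraph*{Step 4: Elimination of the slow particles.}
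Let $w=\sqrt{\delta/t}$. By \eqref{cob} and \eqref{slowonly}, $\exp(i\theta R_t/\sqrt t)$ is within $o(1)$ of a function of the slow lines of $\omega$ and of $\Phi_t\omega$. By \eqref{slow} and its reversal, none of these lines takes part in a collision during $[0,t]$, except with probability $C\delta^{1/4}$. The slow lines of $\Phi_t\omega$ are then determined by those of $\omega$ and by $Q_t$. Outside an event of the same size, resampling the slow lines does not alter the path on $[0,t]$, and this path nearly determines $R_t$. We may therefore freeze the slow lines at a typical value. Letting $\delta\to0$, we obtain deterministic functions $f_t$, bounded by one, with
\begin{equation}\label{ft}
\E\bigl|\exp(i\theta R_t/\sqrt t)-f_t(Q_t)\bigr|\to0 .
\end{equation}

Choose a simple $g$ with $\|g-h\|\le\eta$, and put $\widetilde R=\widetilde N^g-A$. Let $\eps=b/\sqrt t$, and let $g_\eps$ be $g$ with all its arguments increased by $\eps$. Then $\widetilde N^g_t\circ B_\eps$ differs from $\widetilde N_t^{g_\eps}$ only in that its compensator contains $\gamma(v+\eps)$ instead of $\gamma(v)$. Since $\gamma'=-v\gamma$ and $\|g_\eps-g\|\to0$, the ergodic theorem and \eqref{Aboost} give
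\[
t^{-1/2}(\widetilde R_t\circ B_\eps-\widetilde R_t)\to b(\langle g,v\rangle-c_A)=O(\eta)
\]
in probability. Now \eqref{ft} holds for $\widetilde R$ up to an error $O(\eta)$, and in that form it involves only the path on $[0,t]$. By Lemma \ref{boost}, it holds under $\mu^\eps$ up to an error $O(\sqrt\eta)$. Letting $\eta\to0$ yields
\[
\E|f_t(Q_t+b\sqrt t)-f_t(Q_t)|\to0\quad\text{for every }b.
\]
The average of $f_t(Q_t+b\sqrt t)$ over $|b|\le B$ is within $|Q_t|/(B\sqrt t)$ of a constant. Hence $|\E\exp(i\theta R_t/\sqrt t)|\to1$ for every $\theta$. The variables $R_t/\sqrt t$ have mean zero, and their squares are uniformly integrable, by \eqref{Abound} and approximation of $h$ by bounded kernels. It follows that $\|R_t\|=o(\sqrt t)$. \qed

\section{Proof of irreversibility in the infinite gas}

We prove parts (b) and (c) of Theorem \ref{line}.

\subsection{Two sweeps with the same future}\label{two}

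Let $I$ be a compact interval of negative velocities, let $B=(0,D)\times I$, and fix $0<w<\min(1,\min_I|v|)$. Choose independently a state $\omega$ with law $\mu$, a line $y\in B$ with law proportional to $dy$, and a target $P''$ uniform on $(D,D+1)\times(0,1)$. Let $\omega_0$ be a sweep of $\omega$ to $P''$, and let $\omega_1$ be a sweep of $\omega+y$ to $P''$. The two lines $P'$ are chosen independently.

Let $E_0$ be the event that $y$ misses the past path of $\omega$. Let $E\subset E_0$ be the event that, in addition, both sweeps succeed for all $P'$, and that $|V|$, the number of ejected particles and their incoming speeds are at most $j_0$. We can make $E_0\setminus E$ as unlikely as we wish by choosing $j_0$, $t_0$ and $W$, in this order. We take $W$ so large that, on $E$, the lines added by the sweeps and all the outgoing lines are faster than $\max(K,1)$. On $E$, the states $\omega_0$ and $\omega_1$ have the same path outside $[0,1]$.

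Consider the densities with respect to $\mu$ of the laws of $\omega$, $\omega+y$, $\omega_0$ and $\omega_1$ restricted to $E$. We may also insert a bounded weight depending on the lines involved in the sweeps. By the Mecke formula, each density is bounded by a polynomial in the number of particles in a bounded set. Except with probability $C_pk^{-p}$, the last condition for success is decided by the lines that meet $[0,k]\times[-k,k]$. Except with a probability of the same order, those with $|v|>w$ are all met by time $Ck$. Hence each density $G$ satisfies
\begin{equation}\label{rapid}
\|G-\E[G\mid\cP_k^w]\|\le C_pk^{-p}.
\end{equation}
For $\omega$ and $\omega+y$, without a weight, the constants do not depend on $j_0$, $t_0$ or $W$. The reason is that the outgoing speeds exceed one and the law of $\omega''$ is fixed.

\subsection{Proof of Theorem \ref{line}(b)}

Let $\|S\varphi\|=\|\varphi\|$, and put $\chi=S\varphi$. Then $h_{\Out(\varphi)}=\chi$, so the additive functional $R=\Out(\varphi)-\In(\chi)$ satisfies $\|R_t\|=o(\sqrt t)$. On $E$, let $\Sigma_i$ be the sum of $\varphi(v^+)-\chi(v)$ over the collisions of the sweep $\omega_i$.

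\paragraph*{Step 1: $\Sigma_0=\Sigma_1$ almost surely on $E$.}
Let $\zeta$ be a bounded weight, and let $G$ be the weighted density of $\omega_1$ minus that of $\omega_0$. The two states have the same past and the same slow lines, so $G$ is $w$-admissible by \eqref{rapid}. For any $\varphi,\chi\in\cB$, we claim that
\begin{equation}\label{surg}
\lim_{t\to\infty}t^{-1}\E\Bigl[R_t\sum_{0\le k<t}G\circ\Phi_k\Bigr]=\E[(\Sigma_1-\Sigma_0)\zeta1_E].
\end{equation}
Both sides are bounded functionals of $(\varphi,\chi)$, the left side uniformly in $t$. For the right side, note that the velocities which do not cancel have bounded densities with compact support in $v\ne0$. So we may take $\varphi,\chi\in C_c(\R\setminus\{0\})$. The increments of $R$ over $[-k,l]$ for the two states then differ by $\Sigma_1-\Sigma_0$ plus a difference of compensators. The latter comes from lines met by one sweep but not by the other. It is bounded, and it tends to zero as $k,l\to\infty$, because every line has exactly one first and one last meeting with each path. This proves \eqref{surg}. For our $\varphi$ and $\chi$ the left side vanishes, and $\zeta$ is arbitrary.

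\paragraph*{Step 2: The functional equation.}
A collision that changes the velocity of the piston from $V_1$ to $V_2$ contributes
\[
c(V_1,V_2)=\varphi\Bigl(\frac{V_1-aV_2}{1-a}\Bigr)-\chi\Bigl(\frac{V_2-aV_1}{1-a}\Bigr).
\]
For large $D$ and suitable parameters, there is a set of $(\omega,P'')$ of positive probability on which $\omega$ has no particle in $(D-1,D+1)$ and $E$ holds for all $y\in(D-\frac23,D-\frac13)\times I$. Fix a typical such pair, and a typical position for $y$. Then $y$ is the last particle ejected. By Step 1, $\Sigma_1$ depends neither on the velocity $v$ of $y$ nor on the velocity $V'$ of its line $P'$.

Let $V_1$ and $V_2$ be the velocities of the piston before and after it hits $y$. All the terms of $\Sigma_1$ other than $c(V_1,V_2)$ are functions of $V_1$ alone or of $V_2$ alone. So $\partial_1\partial_2c=0$ as a distribution, which says that $\varphi''(v^+)=\chi''(v)$. Here $v$ ranges over $I$, and $(v,v^+)$ ranges over a parallelogram with $v^+>0$. Thus $\chi''$ is constant on $I$, and it equals $\varphi''$ on an interval of positive velocities.

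The interval $I$ is arbitrary. Moreover, the hypothesis on $R$ is preserved by reflection, and by $(t,x)\mapsto(-t,-x)$, which exchanges $\varphi$ and $\chi$. Hence there are polynomials $p_\pm$ of degree at most two and affine functions $l_\pm$ such that
\[
\chi=p_+,\quad\varphi=p_-+l_-\quad\text{on }v<0,\qquad
\chi=p_-,\quad\varphi=p_++l_+\quad\text{on }v>0.
\]
Conservation of momentum and energy shows that, as a function of $v$ and $V'$,
\[
\Sigma_1=M(p_+-p_-)(V')+l_-(v_1^+)+\sum l_+(v^+)+\text{const}.
\]
Here $v_1^+$ is the outgoing velocity of $y_1$, and the sum runs over the collisions on the right. Only the outgoing velocities of $y$ and $y_2$ depend on $v$, and their derivatives are $-a$ and $1$. Hence $l_+$ is constant, and by symmetry so is $l_-$. Independence of $V'$ now shows that $p_+-p_-$ is constant. It follows that $\Sigma_1-\Sigma_0=l_+$. So $l_+=0$, and likewise $l_-=0$.

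We conclude that $\varphi=p_-+b1_{v>0}$ and $\chi=p_-+b1_{v<0}$ for a constant $b$. The identity $\langle\chi,v\rangle=\langle\varphi,v\rangle$ forces $b=0$. \qed

\subsection{Fast particles make the position uncertain}

\begin{lem}\label{spread}
Let $Q$ and $Q'$ be the paths of two conditionally independent copies given $\cP_0^K$. For each $T>0$, the average over $0\le j<t/T$ of the probability that $|Q_{jT}-Q'_{jT}|\le1$ tends to zero as $t\to\infty$.
\end{lem}

\begin{proof}
We use the notation of Section \ref{mart} with $A=Q$, and we first show that $h^K\ne0$. Since $\langle h,v\rangle=1$, reflection symmetry gives an interval $I$ as above with $\int_I\bar h\gamma\ne0$. By the Mecke formula and the martingale isometry,
\begin{equation}\label{response}
\lim_{\lambda\to0}\E\bigl[(F_\lambda(\omega+y)-F_\lambda(\omega))1_{E_0}\bigr]
=\Bigl(\int_Bdy\Bigr)^{-1}\E\int_B1_{t_y>0}\,h[y]\,dy .
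\end{equation}
Up to a set of measure $o(D)$, the lines of $B$ with velocity $v$ are those first met during $(0,D/|v|)$. By \eqref{palm} and Lemma \ref{tail}, the right side tends to $\int_I\bar h\gamma/\int_I\gamma$ as $D\to\infty$. Fix $D$ such that it is nonzero.

For every $w'$-admissible $G$ we have
\begin{equation}\label{adm}
\bigl|\lim_{\lambda\to0}\E[F_\lambda G]\bigr|=\Bigl|\sum_{k\ge0}\E\bigl[G(N_{k+1}^{h^{w'}}-N_k^{h^{w'}})\bigr]\Bigr|\le\|h^{w'}\|\,\|G\|_{*,w'} .
\end{equation}
Take $w'=w$, and let $G$ be the difference of the densities of $\omega+y$ and $\omega$ on $E_0\setminus E$. Its $L^2$ norm can be made arbitrarily small while \eqref{rapid} holds uniformly. So $\|G\|_{*,w}$ can be made arbitrarily small. Hence the left side of \eqref{response} remains nonzero when $E_0$ is replaced by a suitable $E$.

Suppose that $h^K=0$. On $E$, the states $\omega+y$ and $\omega_1$ have the same past and the same lines with $|v|\le K$. So the difference of their densities is $K$-admissible. The same is true of $\omega$ and $\omega_0$. By \eqref{adm}, our nonzero limit equals $\lim\E[(F_\lambda(\omega_1)-F_\lambda(\omega_0))1_E]$. But this limit is zero, because the two paths coincide after time $1$. Thus $h^K\ne0$.

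Choose a test kernel $g$ for $\cP^K$ with $r=\langle h^K,g\rangle\ne0$. Let $(q,q',\zeta)$ be a subsequential limit in law of $t^{-1/2}(Q_{st},Q'_{st},N^g_{st})$, where $N^g$ is evaluated on the first copy. Both $Q$ and $N^g$ are approximated by $\cP^0$-martingales with stationary ergodic increments. So $(q,\zeta)$ is a planar Brownian motion, and by \eqref{hw} its components have covariance $r$ per unit time. Also, $\zeta$ remains a martingale when all of $q'$ is adjoined to the filtration of $(q,\zeta)$.

Let $\iota_s$ be the indicator of $\{q_s=q'_s\}$, and let $\Delta$ denote an increment over $[s,s+d]$. Consider
\[
d^{-1}\E\int_0^1\iota_s\,(\Delta q-\Delta q')\,\Delta\zeta\,ds .
\]
The integrand vanishes unless $\iota_s\ne\iota_{s+d}$. By H\"older's inequality and the continuity of translations in $L^1$, the expression tends to zero with $d$. On the other hand, the term containing $q'$ has mean zero, and $d^{-1}\Delta q\,\Delta\zeta$ converges weakly in $L^2$ to $r$. So the limit is $r\,\E\int_0^1\iota_s\,ds$. Therefore $q_s\ne q'_s$ almost surely for almost every $s$, which proves the lemma.
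\end{proof}

\subsection{Loss of memory}

For a line $y=(x,v)$, let $y^r=(x+vr,v)$ be the parallel line that arrives everywhere earlier by $r$. By \eqref{palm}, the formula $g^{(r)}[y]=g[y^r]$ defines a semigroup of isometries of the space of kernels. Let $P_r$ be its adjoint. Thus, when $t_{y^r}>0$, the conditional expectation of $g[y]$ given the path up to time $t_{y^r}$ is $(P_rg)[y^r]$.

\begin{lem}\label{mix}
If $g$ is a bounded kernel and $\bar g=0$, then $\|P_rg\|\to0$ as $r\to\infty$.
\end{lem}

\begin{proof}
The ranges of the isometries are the $L^2$ spaces of a decreasing family of $\sigma$-fields, with respect to each of which $v$ is measurable. Let $H$ be the conditional expectation of $g$ given their intersection. Then $H$ is bounded, $\bar H=0$, and $\|P_rg\|\to\|H\|$. We fix a typical $v$ and show that $H(\cdot,v)=0$.

Let $T$ be large. Start the piston at a uniform point $z$ of an interval of length $T^{3/4}$ centered at $0$. Let $y$ be the line with velocity $v$ that reaches $0$ at time $4T$, and put $H_*=H[y]$. With high probability, $3T<t_y<5T$ and the piston stays in the interval during $[-T,5T]$. We may thus regard the interval as a circle. Its length is much larger than $\sqrt T$, so by \eqref{palm} the law of $\Phi_{t_y}\omega$ converges in total variation to the conditional law of $m$ given $v$.

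For every $r$, the value $H[y]$ is determined by the path before $t_{y^r}$, and $t_{y^r}\to-\infty$ as $r\to\infty$. So $H_*$ agrees with high probability with a $\cP^0_{-T}$-measurable function. Approximating $H$ by functions of a bounded stretch of the path shows that $H_*$ is also within $o(1)$ of an $\cF^0_T$-measurable function that depends on the path only up to time $5T$. Apply Proposition \ref{hopf}. By \eqref{slow}, the slow lines at time $s$ influence the path on $[s,5T]$ only with probability $C\delta^{1/4}$. Letting $\delta\to0$, we find that for most $s\in[-T/2,T/2]$ the function $H_*$ is within $o(1)$ of a bounded function $f_s(z_s)$.

Choose two such times with $s'-s\ge T/4$. Then $f_s(z)$ is close to $\E f_{s'}(z+Q_{s'-s})$. By Lemma \ref{boost}, translating the law of $Q_{s'-s}$ by a fixed amount changes it by $o(1)$ in total variation. So replacing $z$ by $z-vr$ changes $H_*$ by $o(1)$. In the limit, $H[y^r]=H[y]$ almost surely for each $r$. Thus $H[y]$ does not depend on the position of $y$, and so it is an invariant function of $\omega$. By ergodicity it is constant, and the constant is $\bar H(v)=0$.
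\end{proof}

\subsection{Proof of Theorem \ref{line}(c)}

We write the proof for one kernel $g$ on $[0,t]$. The general case differs only in that the kernel changes at finitely many of the windows introduced below. By approximation, we may assume that $g$ is bounded and has compact support in $v\ne0$. We must show that, uniformly over $\cP_0^K$-measurable $H$ with $|H|\le1$,
\begin{equation}\label{goalc}
\E\bigl[H\exp(iN_t^g/\sqrt t)\bigr]-\E[H]\exp(-\|g\|^2/2)\to0 .
\end{equation}

Fix $\eps>0$. By Lemma \ref{mix}, choose $r$ with $\|P_r(g1_{|v|\le K})\|<\eps$. As $w\to0$, the probability that a previously unmet particle with $|v|\le w$ arrives between $t_{y^r}$ and $t_y$ tends to zero. So we can fix $w>0$, smaller than all speeds in the support of $g$, such that the bound persists when $P_r$ is defined by conditioning on $\cP^w$. Call a line \emph{moderate} if $w<|v|\le K$. Given $\cP_0^w$, the function $H$ depends only on the Poisson process of unmet moderate lines.

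\paragraph*{Step 1: A splitting into windows.}
Let $T$ be large, and put $d=T^{2/3}$ and $x_j=\lfloor Q_{jT}\rfloor$. For $x\in\mathbb Z$, let $B_{x,j}$ be the set of moderate lines that pass $x$ by time $jT+d$. Let $C_{x,j}$ be the set of those that pass $x$ during $(jT+d,(j+1)T]$. Let $\cG_j$ be generated by $\cP^w_{jT}$, by the lines in $B_{x_i,i}$ for $0\le i\le j$, and by those in $C_{x_i,i}$ for $0\le i<j$.

Consider the event $E_j$ that
\[
|Q_s-Q_{jT}|+2\le w\bigl(d+\max(jT-T-s,0)\bigr)\quad\text{for all }s\le jT.
\]
Its probability tends to one as $T\to\infty$. On $E_j$, the moderate lines revealed by $\cG_j$ are exactly those of $B_{x_j,j}$.

Let $X_j$ be $1_{E_j}$ times the increment of $N^g$ over $(jT+2d,(j+1)T-d)$, stopped at the first $s\ge jT$ with $|Q_s-Q_{jT}|+1\ge wd$. The $X_j$ form a stationary ergodic sequence of martingale differences for $(\cG_j)$, bounded in $L^4$. For large $T$,
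\[
\Bigl\|N_t^g-\sum_{j<t/T}X_j\Bigr\|\le\eps\sqrt t+O(1).
\]
Given $\cG_j$, the variable $X_j$ depends only on $\xi\cap C_{x_j,j}$ and on lines faster than $K$. Put
\[
\widehat X_j=\E[X_j\mid\cG_j,\ \xi\cap C_{x_j,j}],\qquad
H_j=\E[H\mid\cG_j,\ \xi\cap C_{x_j,j}]-\E[H\mid\cG_j].
\]
Then $\sum_j\|H_j\|^2\le1$. By conditional independence, $\E[HX_j\mid\cG_j]=\E[H_j\widehat X_j\mid\cG_j]$.

\paragraph*{Step 2: Groups of nearly parallel lines.}
Given $\cG_j$, expand $\widehat X_j$ in the chaos of $\xi\cap C_{x_j,j}$. There is no constant term. For $\eta>0$, call a term \emph{narrow} if the values of $1/v$ on its lines all lie within $\eta$ of one another. Otherwise call it \emph{wide}.

By the martingale isometry, the first order coefficient at $y$ is the conditional expectation given $\cG_j$ of $g[y]$, restricted to the event that $y$ is counted in $X_j$. Outside a set of pairs $(\omega,y)$ of measure $o(T)$, the line $y$ is counted, $t_{y^r}\ge jT$, and all the moderate lines revealed by $\cG_j$ have been met by time $t_{y^r}$. By Jensen's inequality and \eqref{palm}, the first order term has squared norm at most $\eps^2T+o(T)$. We now fix $T$ large.

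A narrow term of higher order contains two moderate lines whose values of $1/v$ differ by at most $\eta$. The total norm of such terms is bounded by the norm of the terms with this property in the chaos expansion of $X_0$ given $\cP_0^w$. By dominated convergence, this tends to zero with $\eta$. So we can fix $\eta$ such that the narrow part of every $\widehat X_j$ has norm at most $2\eps\sqrt T$.

\paragraph*{Step 3: Lines with different velocities arrive together at few places.}
Expand $H$, given $\cP_0^w$, in the chaos of the unmet moderate lines. Let $H_{x,j}$ consist of the terms whose lines all lie in $B_{x,j}\cup C_{x,j}$ and include two lines of $C_{x,j}$ whose values of $1/v$ differ by more than $\eta$. On $E_j$, the wide part of $H_j$ is $H_{x_j,j}$. We claim that
\begin{equation}\label{convex}
\sum_{x\in\mathbb Z}\sum_j\|H_{x,j}\|^2\le C(T,w,\eta).
\end{equation}
It suffices to show that a given finite set of lines is counted for a bounded number of pairs $(x,j)$. Let $L(x)$ be the last time at which one of its lines passes $x$. The function $L$ is convex, with slopes between $-1/w$ and $1/w$. If the set is counted for $(x,j)$, then $j$ is determined by $x$. Moreover, two of its lines pass $x$ after time $L(x)-T$, and their slopes $1/v$ differ by more than $\eta$. With $k=\lceil3T/\eta\rceil$, this gives
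\[
L(x+k)+L(x-k)-2L(x)\ge\eta k-2T\ge T .
\]
These second differences are nonnegative, and their sum over $x\in\mathbb Z$ is at most $2k^2/w$. This proves \eqref{convex}.

Let $p_j(x)$ be the conditional probability of $\{x_j=x\}$ given $\cP_0^K$. Since $H_{x,j}$ is $\cP_0^K$-measurable, \eqref{convex} implies that for each $\kappa>0$,
\[
\sum_j\E\bigl[|H_{x_j,j}|^21_{p_j(x_j)\le\kappa}\bigr]\le\kappa\,C(T,w,\eta).
\]
By Lemma \ref{spread}, the average over $j<t/T$ of the probability that $p_j(x_j)>\kappa$ tends to zero. On this latter event we use $\sum_j\|H_j\|^2\le1$ and the $L^4$ bound on $\widehat X_j$. Apply the Cauchy--Schwarz inequality to each piece, and let $t\to\infty$ and then $\kappa\to0$. Only the narrow terms survive, and we get
\begin{equation}\label{orth}
\limsup_{t\to\infty}\ t^{-1/2}\sum_{j<t/T}\E\bigl|\E[HX_j\mid\cG_j]\bigr|\le2\eps .
\end{equation}

\paragraph*{Step 4: Conclusion.}
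Following McLeish \cite{Mc}, form the product $\prod_{j<t/T}(1+iX_j/\sqrt t)$, stopped once $\sum X_j^2$ exceeds $(\|g\|^2+1)t$. The partial products before the last factor are bounded in terms of $\|g\|$, so the stopped products are uniformly integrable. Telescoping and \eqref{orth} show that the expectation of $H$ times the product is $\E H+O(\eps)+o(1)$. By the ergodic theorem, the product differs from
\[
\exp\Bigl(i\sum_{j<t/T}X_j/\sqrt t+\|X_0\|^2/(2T)\Bigr)
\]
by $o(1)$ in probability. Letting $\eps\to0$ proves \eqref{goalc}. \qed

\section{Proof of the main result for the closed system}

We prove Theorem \ref{main}, with $S$ taken from Theorem \ref{line}.

\paragraph*{Step 1: Reduction to equilibrium.}
The logarithm of the likelihood ratio between the intensities $nf_n\nu$ and $n\nu$ is $Y_0(\psi)-\|\psi\|^2/2+o(1)$ in probability. By Le Cam's third lemma \cite{vdV}, it suffices to prove (a) when $f_n=1$.

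If $X(0)$ had density proportional to $\exp(-U)$, the initial law would be a mixture of Gibbs measures, and hence invariant. Our law is this invariant law conditioned on $|X|\le n^{-1/3}$. The number $n_-$ of particles to the left of the piston is conserved, and for $|X|\le1$ it equals $2n+nX+O(\sqrt n)$. Our law is therefore within $o(1)$ in total variation of the invariant law conditioned on $|n_--2n|\le n^{2/3}$, which is itself invariant. So at every time, up to $o(1)$ in total variation, the gas is Poisson with intensity $n\nu$ and is independent of the piston, which has its initial law.

\paragraph*{Step 2: Comparison with the infinite gas.}
Fix $\tau\ge0$ and $\delta\le1$. A particle that leaves $\{|x|<1/2\}$ with velocity $v$ stays away for the time $1/|v|+2|v|>1$. Hence the phase points at time $\tau$ whose free trajectories enter the rectangle
\[
[\tau,\tau+\delta]\times[-n^{-1/4},n^{-1/4}]
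\]
correspond bijectively to the straight lines that meet this rectangle. Center space at $X(\tau)$ and time at $\tau$, and magnify both by $n$. Since $\Psi$ preserves $\nu$, these lines form a Poisson process of intensity $dy$. Complete it by independent lines to a state $\omega$ of the infinite gas.

The two pistons move identically as long as they stay in the rectangle. By Lemma \ref{tail}, with high probability they stay there during the whole interval. In particular, with high probability $|X|<n^{-1/4}$ throughout any fixed time interval.

We use test functions of the form $\varphi=\varphi_0+\varphi_*$. Here $\varphi_0$ is supported in a compact set of phase points whose backward free trajectories avoid the origin for the time $\delta$. The function $\varphi_*$ is given, for some $0=s_0<\dots<s_k=\delta$, by
\[
\varphi_*(\Psi_{\delta-s}(0,v))=\varphi_i(v)\quad\text{for }s_{i-1}<s<s_i,\qquad\varphi_i\in\cB,
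\]
and it vanishes elsewhere. Such functions are dense in $L^2(\nu)$.

With high probability, $Y_{\tau+\delta}(\varphi_0)=Y_\tau(\varphi_0\circ\Psi_\delta)$. By Lemma \ref{flux}, $Y_{\tau+\delta}(\varphi_*)$ is asymptotic to $n^{-1/2}$ times the sum of the increments of $\Out(\varphi_i)$ over $[ns_{i-1},ns_i]$. In the same way, $Y_\tau(\cT_\delta\varphi_*)$ is asymptotic to the corresponding sum for $\In(S\varphi_i)$. The offsets $X(\tau)$ and $X(\tau+\delta)$ do not matter here, since they tend to zero and are asymptotically independent of the gas at those times. Theorem \ref{line}(a) now gives
\begin{equation}\label{onestep}
Y_{\tau+\delta}(\varphi)=Y_\tau(\cT_\delta\varphi)+\Xi+o(1),\qquad
\Xi=n^{-1/2}\sum_i\bigl(N^{g_i}_{ns_i}-N^{g_i}_{ns_{i-1}}\bigr),
\end{equation}
in probability, where $g_i=h_{\Out(\varphi_i)}-S\varphi_i$. We have $\bar g_i=0$, and the variance of $\Xi$ is $\|\varphi\|^2-\|\cT_\delta\varphi\|^2$.

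\paragraph*{Step 3: Independence of the noise from the past.}
Let $H=\exp(i\sum_lY_{\tau_l}(\chi_l))$, with finitely many times $\tau_l\le\tau$ and with $\chi_l\in L^2(\nu)$. We claim that
\begin{equation}\label{indep}
\E[H\exp(i\Xi)]-\E[H]\exp\bigl(-\tfrac12(\|\varphi\|^2-\|\cT_\delta\varphi\|^2)\bigr)\to0 .
\end{equation}
Put $K=\tau+2$. Among the phase points used in Step 2, let $\mathcal R$ consist of those whose lines have speed greater than $K$ and cross the origin after time $\tau+n^{-1/5}$. For these, $\vartheta(v)>2\tau+4$. Their free trajectories therefore stay outside $[-n^{-1/4},n^{-1/4}]$ during $[0,\tau]$. So with high probability the particles in $\mathcal R$ have not met the piston, and removing them does not alter the history of the rest of the system. On that event,
\[
H=H'\exp(iY_\tau(\chi1_{\mathcal R})),\qquad\chi=\sum_l\chi_l\circ\Psi_{\tau_l-\tau},
\]
where $|H'|=1$ and $H'$ depends only on the piston and the particles outside $\mathcal R$ at time $\tau$.

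Condition on $X(\tau)$ and on the particles not used in Step 2, all of which are independent of $\omega$. With high probability, every line used in Step 2 that is faster than $K$ and lies outside $\mathcal R$ has been met by the microscopic time $n^{9/10}$. So $H'$ agrees with high probability with a $\cP^K_{n^{9/10}}$-measurable function. Moving the origin of time to $n^{9/10}$ changes the normalized martingales by $o(1)$.

By Lemma \ref{flux}, after refining the partition $(s_i)$, we can approximate $Y_\tau(\chi1_{\mathcal R})$ arbitrarily well by a sum like $\Xi$, with kernels $g_i'\in\cB$ supported in $|v|>K$. Apply Theorem \ref{line}(c) once to the kernels $g_i+g_i'$ and once to the kernels $g'_i$. Since $g_i$ is orthogonal to $g_i'$, the two Gaussian factors differ exactly by the factor in \eqref{indep}. This proves the claim.

Since $Y_\tau(\cT_\delta\varphi)$ may be included in $H$, \eqref{onestep} and \eqref{indep} express joint characteristic functions at times up to $\tau+\delta$ through those at times up to $\tau$. This relation extends to all $\varphi\in L^2(\nu)$, because $Y_\tau(\varphi)$ has norm $\|\varphi\|$ for a Poisson gas. The field $Y_0$ converges to white noise on $L^2(\nu)$. Induction on the number of time steps gives part (a).

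\paragraph*{Step 4: Relaxation.}
The fields $Y_\tau(1)$ and $Y_\tau(e)$ are conserved up to $o(1)$. By (a), the functions $1$ and $e$ are fixed by the contractions $\cT_\tau$, and hence by their adjoints. So $\Pi\cT_\tau\varphi=\Pi\varphi$. It suffices to show that every weak limit point $\chi$ of $\cT_\tau\varphi$, as $\tau\to\infty$, lies in the span of $1$ and $e$.

The norm $\|\cT_\tau\varphi\|$ converges. Therefore $(1-\cT_s^*\cT_s)^{1/2}\cT_\tau\varphi\to0$ for every $s$, and so $\|\cT_s\chi\|=\|\chi\|$ for every $s$. Put $b(s,v)=\chi(\Psi_s(0,v))$. Applying Theorem \ref{line}(b) on successive unit intervals of time, we find that $\cT_s\chi=\chi\circ\Psi_s$ and that
\[
b(s,v)=b_0(s)+b_1(s)v+b_2(s)v^2\quad\text{for almost all }s>0\text{ and }v.
\]
On the other hand, $b(s+\vartheta(v),v)=b(s,-v)$, so $b(\cdot,v)$ has period $2\vartheta(v)$. Choosing three typical values of $v$ shows that each $b_i$ is a finite sum of periodic functions. So the mean value of $b(s,v)\exp(-i\lambda s)$ over $s>0$ exists and is a polynomial in $v$. For $\lambda\ne0$ it vanishes unless $\lambda\vartheta(v)\in\pi\mathbb Z$, which happens for only countably many $v$. Hence the polynomial is zero. It follows that $b$ does not depend on $s$, and then that it is even in $v$. Thus $\chi=b_0+2b_2e$, which proves (b). \qed

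\section{Appendix: proof of Proposition \ref{hopf}}\label{app}

We first show that, from most states, the distant incoming particles have a reasonable chance of steering the piston away from a given slow line. Given $L$ and $\ell$, put
\[
\Theta=\exp(\ell^{11/4}),\qquad
\cE_r=\{Q_s<r+s/L\text{ for all }s\ge0\},\qquad
I_r=I(L,\Theta r),\qquad q_r=\E_{I_r}1_{\cE_r}.
\]

\begin{lem}\label{escape}
There is $\ell_0$ such that if $\ell_0\le\ell\le(\log L)^{1/3}$ and $r=L\ell^{-6}$, then
\[
\mu\bigl(q_r<\exp(-\ell^{5/2})\bigr)\le\ell^{-6}.
\]
\end{lem}

\begin{proof}
For $r\ge\ell L$, \eqref{cone} gives $\mu(q_r<1/2)\le\ell^{-7}$. We show that, for $L\ell^{-6}\le r\le\ell L$ and $\exp(-\ell^{5/2})\le c\le1$,
\begin{equation}\label{double}
\mu\bigl(q_r<c\exp(-C_1\ell^2)\bigr)\le\mu(q_{2r}<c)+\ell^{-7}.
\end{equation}
The lemma then follows after $O(\log\ell)$ iterations.

Apply Lemma \ref{boost} with $t=(r/\ell)^2$, $\eps=-2r/t$ and $D=\Theta r$. The norms of $\Lambda$ and $\Lambda^-$ are at most $\exp(C\ell^2)$. The error in that lemma is at most $1/\Theta$, and $J_0\subset I_r$. Define
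\[
\Gamma_0=\{q_r<c\exp(-C_1\ell^2)\},\qquad
\Gamma_1=\{\max_{0\le s\le t}|Q_s-\eps s|<r\},\qquad
\Gamma_2=\{q_{2r}\circ\Phi_t\ge c/2\}.
\]
We estimate these events under $\Lambda\mu$. The event $\Gamma_0$ is independent of $\Lambda$, so it has probability $\mu(\Gamma_0)$. The event $\Gamma_1$ fails with probability at most $C\ell^{-8}$, by Lemma \ref{tail} for $\mu^\eps$. The event $\Gamma_2$ fails with probability at most $\E[\Lambda^-1_{q_{2r}<c/2}]+1/\Theta$. Resampling $\xi\cap J_0^-$ makes $q_{2r}$ independent of $\Lambda^-$. By \eqref{resample} and \eqref{cone}, it changes $q_{2r}$ by at most $\Theta^{-10}$ in $L^1$. So $\Gamma_2$ fails with probability at most $\mu(q_{2r}<c)+2/\Theta$.

Suppose that \eqref{double} is false. Then $\Gamma_0\cap\Gamma_1\cap\Gamma_2$ has probability at least $\ell^{-7}/2$ under $\Lambda\mu$. By the Cauchy--Schwarz inequality, it has probability at least $\exp(-C\ell^2)$ under $\mu$.

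Now view $\Gamma_0\cap\Gamma_1$ as an event for $\Phi_t\omega$. If the past path of $\Phi_t\omega$ misses $I_{2r}$, changing its lines in $I_{2r}$ does not affect this event. Indeed, on $\Gamma_1$ those lines belong to $I_r$ at time zero. By \eqref{resample},
\[
\mu(\Gamma_0\cap\Gamma_1\cap\Phi_t^{-1}\cE_{2r})
\ge\E[1_{\Gamma_0\cap\Gamma_1}\,q_{2r}\circ\Phi_t]-\Theta^{-10}
\ge\tfrac14c\exp(-C\ell^2).
\]
But $\Gamma_1\cap\Phi_t^{-1}\cE_{2r}\subset\cE_r$, and $\mu(\Gamma_0\cap\cE_r)=\E[1_{\Gamma_0}q_r]\le c\exp(-C_1\ell^2)$. This is a contradiction when $C_1$ is large.
\end{proof}

\paragraph*{Step 1: A splitting according to velocities.}
Put $\eta=\delta^{1/3}$. Let $G$ and $F$ be the past and future approximations of $H$ in Proposition \ref{hopf}, chosen with modulus at most one. We estimate the integrand at a time $s$. To simplify the notation we take $s$ as the origin of time, and we treat $z_s$ as a parameter.

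Fix a large $\ell_*\ge\ell_0$. For those $i\ge0$ with $L_i:=2^{-i}/w\ge\exp(\ell_*^3)$, divide the lines with $1/L_i<|v|\le2/L_i$ into four \emph{blocks}, according to the signs of $x$ and $v$. One more block consists of $V$ and all the faster lines. Averaging over all the blocks is conditional expectation given $\cS_0^w$. Averaging over them one at a time gives
\begin{equation}\label{blocks}
\|H-\E[H\mid\cS_0^w]\|^2\le2\eta+\sum_A|\langle(1-\E_A)F,\Pi_AG\rangle|,
\end{equation}
where $\Pi_A$ averages over the blocks that precede $A$. For fixed $\ell_*$, Lemma \ref{local} shows that the term of the additional block tends to zero with $\delta$.

\paragraph*{Step 2: Control of an individual block.}
By reflection, and by time reversal with $F$ and $G$ exchanged, it suffices to treat $A=\{x>0,\ 1/L<v\le2/L\}$ with $L=L_i$. Define $\ell=\ell_i$ by
\[
\ell^3=\max\bigl(\ell_*^3,\min(i,\log L)\bigr).
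\]
Use the notation of Lemma \ref{escape}, with $r=L\ell^{-6}$, $I=I_r$, $\cE=\cE_r$ and $q=q_r$. Let $\Gamma$ be the event that the past path misses $I$. It does not depend on $\xi\cap I$, and it fails with probability at most $\Theta^{-10}$.

Put $f=\E_IF$ and $A'=A\cap\{x\ge r\}$. The set $A\setminus A'$ has measure at most $\ell^{-6}$. Applying \eqref{resample} to $G$, we see that the term of $A$ in \eqref{blocks} is at most $\|(1-\E_{A'})f\|_1+C\ell^{-6}$.

On $\cE$ the future path misses $A'$. Hence neither $q$ nor $\E_I[F1_\cE]$ depends on $\xi\cap A'$. We also have
\[
fq=\E_I[F1_\cE]-\Delta,\qquad\Delta=\E_I[F(1_\cE-q)].
\]
Dividing by $q$ and using Lemma \ref{escape} gives
\[
\|(1-\E_{A'})f\|_1\le C\ell^{-6}+2\Theta\|\Delta1_\Gamma\|_1 .
\]

Write $\|\Delta1_\Gamma\|_1=\E[FX]$ with $X=\zeta1_\Gamma(1_\cE-q)$, where $|\zeta|\le1$ and $\zeta$ does not depend on $\xi\cap I$. The product of $1_\Gamma$ with any $\cP_0^{1/L}$-measurable function does not depend on $\xi\cap I$ either. Hence $\E[X\mid\cP_0^{1/L}]=0$.

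Let $t=\Theta^2L^2$. By Lemma \ref{tail}, outside an event of probability $\Theta^{-10}$, the event $\cE$ is decided by time $t$, and every line outside $I$ with $|v|>1/L$ has been met by then. So $X$ is within $C\Theta^{-10}$ in $L^1$ of a $\cP_t^{1/L}$-measurable function. Restoring the original time variable, we conclude that the term of $A$ is at most
\[
C\ell^{-6}+2\Theta\,b_i(s),\qquad
b_i(s)=\bigl\|\E[F\mid\cP_{s+t}^{1/L}]-\E[F\mid\cP_s^{1/L}]\bigr\| .
\]

\paragraph*{Step 3: Summation.}
Since $G$ is $\cP_s^{1/L}$-measurable, $b_i(s)\le2\eta$. By orthogonality of martingale increments, $\int b_i(s)^2\,ds\le t$. So the average of $b_i$ over $[-T/2,T/2]$ is at most
\[
\min\bigl(2\delta^{1/3},\ \Theta2^{-i}\delta^{-1/2}\bigr)\le2\Theta\,2^{-i/4}\delta^{1/8}.
\]
We have $\Theta^2\le C(\ell_*)\exp(2i^{11/12})$ and $\sum_i\ell_i^{-6}\le C\ell_*^{-3}$. The dyadic blocks thus contribute at most $C\ell_*^{-3}+C(\ell_*)\delta^{1/8}$ to the average of \eqref{blocks}. Choosing $\ell_*$ large and then $\delta$ small completes the proof. \qed

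\end{document}
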